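\documentclass[twoside,leqno,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem*{hyp}{Hypothesis L}
\newcommand{\dif}{\mathrm{d}}
\newcommand{\Nm}{\mathbf{N}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\II}{\mathcal{I}}
\newcommand{\qq}{\mathfrak{q}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ov}{\overline}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\diag}{\mathrm{diag}}
\newcommand{\mat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

\begin{document}

\title[A zero-free half-plane for Hasse-Weil $L$-functions]{A Zero-free Half-plane for Hasse-Weil $L$-functions under the Lindel\"of Hypothesis}
\author{Claude}
\date{Autonomous unpublished manuscript}

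\begin{abstract}
We prove that the generalized Lindel\"of hypothesis implies the quasi-Riemann hypothesis for the $L$-function of every elliptic curve over $\mathbb{Q}$ with $j\neq 0$. With the critical line at $\Re s=1/2$, there is then no zero in $\Re s>67/68$. The same holds for all tempered cusp forms on $\mathrm{GL}(2)$ over $\mathbb{Q}(\sqrt{-3})$. The Lindel\"of hypothesis is needed only in the conductor aspect of sextic twists. The main tool is an unconditional summation formula for the convolution of a twisted cusp form with the cubic theta function.
\end{abstract}

\maketitle

\noindent {\bf Mathematics Subject Classification (2020)}: 11M26, 11M41, 11F30, 11F37, 11G40, 11L40. \newline

\noindent {\bf Keywords}: quasi-Riemann hypothesis, Lindel\"of hypothesis, elliptic curve $L$-functions, sextic characters, cubic theta function

\section{Introduction and Statements of Results}

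The bounds of A. Brumer \cite{Br}, D. R. Heath-Brown \cite{HB3} and M. P. Young \cite{Yo} for the average analytic rank of elliptic curves assume the Riemann hypothesis for Hasse-Weil $L$-functions. S. Baier and L. Zhao \cite{BZ} obtained a bound below $2$ under this assumption alone, and at the end of their paper they identified the zeros off the critical line as the obstacle to going further. We study these zeros for a single curve. The basic question is the quasi-Riemann hypothesis: do the zeros stay a fixed distance away from the edge of the critical strip? \newline

In degree one this question has recently been answered. OpenAI \cite{OAI} showed that Dirichlet $L$-functions, and finite order Hecke $L$-functions of $K=\mathbb{Q}(\sqrt{-3})$, do not vanish for $\Re s>7/8$. Other number fields are treated by B. Liu \cite{Liu}. For an elliptic curve without complex multiplication, we know of no zero-free region wider than the classical one of de la Vall\'ee Poussin type. Nor do we know of an earlier proof of a zero-free half-plane under the Lindel\"of hypothesis. The classical consequences of that hypothesis are density theorems, such as that of G. Hal\'asz and P. Tur\'an \cite{HT}; see J. Pintz \cite{Pi} for recent work. They make zeros far from the critical line rare, but do not exclude them. \newline

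We show that the Lindel\"of hypothesis does exclude them. All $L$-functions are normalized to have critical line $\Re s=1/2$. Let $\pi$ be a unitary cuspidal automorphic representation of $\mathrm{GL}(2)$ over $K$. We use the following special case of the generalized Lindel\"of hypothesis.

\begin{hyp}
For every Hecke character $\psi$ of $K$ and every $\eps>0$ there is an $A$ such that
\[ |L(\tfrac12+it,\psi\chi)|+|L(\tfrac12+it,\pi\otimes\psi\chi)|\ll_{\pi,\psi,\eps}(\Nm\mathfrak{f})^{\eps}(1+|t|)^A \]
for all real $t$ and all Hecke characters $\chi$ with $\chi^6=1$, where $\Nm\mathfrak{f}$ is the norm of the conductor of $\chi$.
\end{hyp}

\begin{theorem}\label{main}
Suppose that $\pi$ is tempered at every place and satisfies Hypothesis L. Then $L(s,\pi\otimes\psi)\neq0$ for $\Re s>67/68$ and every Hecke character $\psi$ of $K$.
\end{theorem}

For forms over $\mathbb{Q}$ this gives the following.

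\begin{corollary}\label{cor1}
Let $f$ be a holomorphic newform of weight at least $2$ and of any level and nebentypus, without complex multiplication by $K$. If the base change of $f$ to $K$ satisfies Hypothesis L, then $L(s,f)\neq0$ for $\Re s>67/68$.
\end{corollary}

\begin{proof}
The base change $\pi$ is cuspidal \cite{La}. It is tempered because the Ramanujan conjecture is known for $f$. Finally, $L(s,\pi)=L(s,f)L(s,f\otimes\chi_{-3})$, and both factors are entire.
\end{proof}

\begin{corollary}\label{cor2}
Let $E/\mathbb{Q}$ be an elliptic curve of conductor $N_E$ with $j(E)\neq0$, and put $a_E(p)=p+1-\#E(\mathbb{F}_p)$. Under Hypothesis L for $E/K$, the non-trivial zeros of $L(s,E)$ satisfy $1/68\le\Re s\le67/68$, and
\[ \sum_{p\le x}\frac{a_E(p)}{\sqrt p}\log p\ll x^{67/68}\log^2(N_Ex)\qquad(x\ge2) \]
with an absolute implied constant.
\end{corollary}

\begin{proof}
The first assertion follows from modularity, Corollary~\ref{cor1} and the functional equation. The second follows from the first by the truncated explicit formula, as in Chapter 5 of \cite{IK}.
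\end{proof}

These results are conditional, and we have not been able to remove Hypothesis L. Section 12 describes what is missing. The summation formula on which they rest, Theorem~\ref{sumformula}, is unconditional. \newline

Several ideas are taken from \cite{OAI}. There the M\"obius function is produced from cubic and sextic Gauss sums, the reciprocal of the target $L$-function is read off from the sixth powers in a Poisson sum, and a contradiction is derived near the rightmost zero of a family. Our mean value estimates use the methods of Heath-Brown \cite{HB2} and of \cite{HT}. The new ingredients are Theorem~\ref{sumformula}, the use of Poisson summation on both of its sides, and the mean value estimate in Theorem~\ref{meanvalue}.

\section{General Approach}

This section is an outline in which local factors are ignored. Let $\lambda(n)$ be the Hecke eigenvalues of $\pi$, $\vartheta(n)$ the coefficients of the cubic theta function, and $\chi_n$ the sextic residue symbol modulo $n$. We start from
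\begin{equation}\label{outline}
\sum_{\Nm h\asymp H}\ \sum_{\Nm n\asymp Y}\lambda(n)\vartheta(n)\chi_n(h).
\end{equation}
Poisson summation in $h$ multiplies $\vartheta(n)$ by a sextic Gauss sum. Up to a Hecke character, the product is $\mu(n)$. Hence \eqref{outline} is essentially
\[ \frac{H}{Y^{1/2}}\sum_{\Nm u\le U}S(u),\qquad S(u)=\sum_{\Nm n\asymp Y}\mu(n)\lambda(n)\ov\chi_n(u),\qquad U=\frac YH. \]
If $L(s,\pi)$ has a zero of real part $\beta$, the sixth powers contribute about $U^{1/6}Y^{\beta}$ to the sum over $u$. \newline

The inner sum in \eqref{outline} is a Rankin-Selberg convolution. In sections 5 and 6 we show that, after a small correction, it transforms into a sum of the same shape and of length $H^4/Y$. We take $H$ slightly smaller than $Y^{1/2}$ and apply Poisson summation to the new sum as well. Its sixth powers contribute less than those of the original sum. So the two evaluations can agree only if the remaining $u$ make up the difference. \newline

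As $U$ is close to $Y^{1/2}$, we must show that the remaining $u$ contribute less than $U^{1/6}Y$ by a power of $Y$. The critical case is a set of $U^{2/3}$ values of $u$ with $|S(u)|\approx Y^{3/4}$. The Hal\'asz-Tur\'an method does not exclude this, even under Hypothesis L. In sections 7 and 8 we reduce $U^{2/3}$ to $U^{31/48}$. \newline

In sections 9 and 10 we carry out the Poisson summation with an additional variable $l$. It attaches to $S(u)$ the weight $\sum_l\chi_l(u)$, which is large only if $u$ is a sixth power. This prevents zeros of other twists from cancelling the given zero. The proof is completed in section 11.

\section{Notations}

Let $\OO$ be the ring of integers of $K$. For $z\in\mathbb{C}$ put $\Nm z=|z|^2$, $\xi(z)=z/|z|$ and $e(z)=\exp(2\pi i\,\mathrm{Tr}(z/\sqrt{-3}))$. We write $\hat W(y)=\int W(z)e(-zy)\,\dif z$, where $\OO$ has covolume $1$. The Mellin transform of $V$ is $\tilde V$. \newline

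An element of $\OO$ is primary if it is $\equiv1\bmod 3$. Evaluated on primary generators, $\xi$ is a character of ideals. By a Hecke character we mean a power of $\xi$ times a character of finite order. Every unitary idele class character is of this form up to a factor $\Nm^{it}$, which only shifts zeros vertically. We may therefore assume that the central character $\omega$ of $\pi$ is a Hecke character. \newline

We fix a sixth power $q$ of a positive integer, divisible by the primes at which $\pi$ ramifies and by all primes below a large absolute constant. Let $\II$ be the set of primary elements prime to $q$. From now on $p$ is a prime in $\II$ and $P=\Nm p$. The Euler factor of $\pi$ at $p$ is $(1-\lambda(p)P^{-s}+\omega(p)P^{-2s})^{-1}$, and $|\lambda(p^a)|\le a+1$. We put
\[ \beta=\sup\{\Re\rho\ :\ L(\rho,\pi\otimes\psi)=0\text{ for some Hecke character }\psi\}. \]

A function of one or more variables in $\OO$ is \emph{tame} if it is periodic modulo a fixed power of $q$. For $n\in\II$ we write $\chi_n=(\cdot/n)_6$, so that $\chi_n^2=(\cdot/n)_3$. Powers of $\chi_n$ vanish on elements not prime to $n$. For square-free $n\in\II$ let
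\[ \tau_j(n)=(\Nm n)^{-1/2}\sum_{x\bmod n}\chi_n^j(x)e(x/n). \]
We put $\vartheta(nd^3)=\tau_2(n)(\Nm d)^{1/2}$ for $n,d\in\II$ with $n$ square-free, and $\vartheta=0$ on the rest of $\II$. \newline

The small positive number $\eps$ and the large number $A$ need not be the same at each occurrence. Implied constants may depend on $\eps$, $\pi$, $q$ and on fixed characters, tame functions and weights. Those in estimates at a single prime $p$ are absolute. Hypothesis L is assumed in Lemmas~\ref{lind} and \ref{halasz} and in sections 7, 8, 10 and 11.

\section{Preliminaries}

We begin with reciprocity and Gauss sums.

\begin{lemma}\label{gauss}
\begin{enumerate}
\item We have $\chi_m(n)=R(m,n)\chi_n(m)$ for $m,n\in\II$, where $R$ is a symmetric bicharacter modulo $4$ with values $\pm1$.
\item For $0\neq u\in\OO$, the function $n\mapsto\chi_n(u)$ is induced by a Hecke character whose conductor has norm $\ll\Nm u$. It is principal if and only if $u$ is a sixth power.
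\item If $mn$ is square-free, then $\tau_j(mn)=\tau_j(m)\tau_j(n)\chi_m^j(n)\chi_n^j(m)$.
\item There is a tame function $\varpi$ on $\II$ with $\varpi(n)=\tau_3(n)$ for square-free $n$, and $\varpi(mn)=\varpi(m)\varpi(n)R(m,n)$ for all $m,n$.
\item We have $\tau_1(p)\tau_2(p)=-\xi(p)\ov\chi_p(4)\varpi(p)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Parts (1) and (2) are cubic and quadratic reciprocity and Kummer theory. Part (3) is the Chinese remainder theorem. Part (4) follows from (3) and the reciprocity law for quadratic Gauss sums \cite[Chapter VIII]{He}. Part (5) combines $\tau_2(p)^3=-\xi(p)$ (see \cite[Section 2]{DR}) with the Hasse-Davenport relation $\tau_1(p)=\ov\chi_p(4)\tau_2(p)^2\tau_3(p)$.
\end{proof}

The next lemma contains all that we use of Hypothesis L.

\begin{lemma}\label{lind}
Let $\psi$ be a fixed Hecke character, $0\neq m\in\OO$, $V\in C_c^\infty(0,\infty)$, $t\in\mathbb{R}$ and $N\gg1$.
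\begin{enumerate}
\item If $n\mapsto\psi(n)\chi_n(m)$ is not principal, then the sums
\[ \sum_{n\in\II}\psi(n)\chi_n(m)e^{-\Nm n/N},\qquad\sum_{n\in\II}\mu^2(n)\psi(n)\chi_n(m)(\Nm n)^{it}V(\Nm n/N) \]
are $\ll N^{1/2}(N\,\Nm m)^{\eps}(1+|t|)^A$.
\item The product $\mathcal{L}(s)=\prod_p(1-\lambda(p)\psi(p)\ov\chi_p(m)P^{-s})^{-1}$ continues holomorphically to $\Re s>1/2$, and $\mathcal{L}(s)\ll(\Nm m)^\eps|s|^A$ for $\Re s\ge1/2+\eps$.
\item If $m$ lies in a fixed coset of $K^{\times6}$, then $1/\mathcal{L}(s)\ll(|s|\,\Nm m)^\eps$ for $\Re s\ge\beta+\eps$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $\Re s\ge1/2+\eps$, each Dirichlet series involved is an $L$-function from Hypothesis L times an absolutely convergent Euler product of size between $(\Nm m)^{-\eps}$ and $(\Nm m)^{\eps}$, up to constants. Parts (1) and (2) follow by the Phragm\'en-Lindel\"of principle and Mellin inversion. In (3) the $L$-function is fixed and has no zeros in $\Re s>\beta$, so Littlewood's argument \cite[Theorem 14.2]{Ti} applies.
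\end{proof}

From it we obtain an inequality of Hal\'asz-Montgomery type. Below, $\|b\|$ is the $\ell^2$-norm.

\begin{lemma}\label{halasz}
Let $\mathcal{R}$ be a set of non-zero elements of $\OO$ of norm at most $U$. If $b$ is supported on $n\in\II$ with $\Nm n\le N$, then
\[ \sum_{u\in\mathcal{R}}\Big|\sum_nb(n)\chi_n(u)\Big|^2\ll\big(U^{1/6}N+|\mathcal{R}|N^{1/2}(UN)^\eps\big)\|b\|^2. \]
\end{lemma}

\begin{proof}
By duality it suffices to bound $\sum_{u'\in\mathcal{R}}|\sum_n\chi_n(uu'^5)e^{-\Nm n/N}|$ for each $u\in\mathcal{R}$. There are $O(U^{1/6})$ elements $u'$ in $uK^{\times6}$, and each contributes $O(N)$. For the others we use Lemma~\ref{lind}.
\end{proof}

We shall twice use the following form of Poisson summation; compare \cite{HB2,BGL}. For a sequence $b$ on the square-free elements of $\II$, put $b_d(n)=b(dn)$ and
\[ T(b,H)=\sup_{\upsilon}\sum_{0<\Nm h\le H}\Big|\sum_nb(n)\upsilon(n)\tau_1(n)\ov\chi_n(h)\Big|^2. \]
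Here $\upsilon$ runs over the completely multiplicative functions bounded by $3$ on all divisors of elements of the support of $b$. Fix a radial Schwartz function $W\ge0$ on $\mathbb{C}$, with $W\ge1$ on the unit disc and $\hat W$ compactly supported.

\begin{lemma}\label{poisson}
Let $\psi$ be a Dirichlet character to a square-free modulus $r\in\II$, with conductor $r_0$. Let $b,b'$ be supported on square-free $n\in\II$ prime to $r$, with $\Nm n\asymp N_1$ and $\Nm n\asymp N_2$ respectively. For $U\ge1$ and $Q=2UN_1N_2\Nm r$ we have
\begin{multline*}
\sum_{u\in\OO}W\Big(\frac u{\sqrt U}\Big)\psi(u)\sum_{n,n'}b(n)\ov{b'(n')}\chi_n(u)\ov\chi_{n'}(u)\ll\mathbf{1}_{r_0=1}U\|b\|\|b'\|\\
+Q^\eps\sum_{d,d'\in\II}\ \sum_{f\mid dr/r_0}\frac{U\,\Nm d}{\Nm f\,(N_1N_2\Nm r_0)^{1/2}}\,T(b_{dd'},H)^{1/2}\,T(b'_{dd'},H)^{1/2},
\end{multline*}
where $H\asymp N_1N_2\Nm(fr_0)/(U(\Nm d)^2)$. The implied constants do not depend on $\psi$.
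\end{lemma}

\begin{proof}
Write $n=dm$ and $n'=dm'$ with $(m,m')=1$, and let $\psi_0$ be the primitive character inducing $\psi$. The character of $u$ is the primitive character $\mathcal{X}=\psi_0\chi_m\ov\chi_{m'}$, restricted to $(u,dr/r_0)=1$. We remove the restriction by a sum of $\mu(f)\mathcal{X}(f)$ over $f\mid dr/r_0$. Poisson summation gives
\[ \sum_u\mathcal{X}(u)W\Big(\frac{fu}{\sqrt U}\Big)=\frac{U\tau(\mathcal{X})}{\Nm f\,\Nm(r_0mm')^{1/2}}\sum_h\ov{\mathcal{X}}(h)\hat W\Big(\frac{h\sqrt U}{fr_0mm'}\Big), \]
where the normalized Gauss sum is
\[ \tau(\mathcal{X})=\tau(\psi_0)\,\psi_0(mm')\chi_m(r_0)\ov\chi_{m'}(-r_0)R(m,m')\,\tau_1(m)\ov{\tau_1(m')}. \]
The term $h=0$ occurs only if $r_0=m=m'=1$ and gives the first term of the bound. All other terms have $\Nm h\le H$.

In these we expand $R(m,m')$ into products of characters and separate the variables in $\hat W$ by Mellin inversion on a line $\Re s\asymp1/\log Q$. We remove the condition $(m,m')=1$ by a sum of $\mu(d')$ over common divisors $d'$, and factor $\tau_1(d'n)$ by Lemma~\ref{gauss}(3). The extra factors in each of the two variables are completely multiplicative. Cauchy's inequality in $h$ finishes the proof.
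\end{proof}

We turn to metaplectic forms. Put $\ba(y)=\diag(y,1)$, $\bn(z)=\mat1z01$, $\bn^-(z)=\mat10z1$ and $g_v=\diag(v^{1/2},v^{-1/2})$ for $v>0$. On the principal congruence subgroup $\Gamma(3)$ of $\SL_2(\OO)$, Kubota's character is
\[ \kappa\mat{a_1}{a_2}{a_3}{a_4}=\Big(\frac{a_3}{a_4}\Big)_3=\ov{\Big(\frac{a_3}{a_1}\Big)}_3 . \]
A function $F$ on $\SL_2(\mathbb{C})$ is $\kappa$-automorphic for a subgroup of $\Gamma(3)$ if $F(\gamma g)=\kappa(\gamma)F(g)$ for all $\gamma$ in that subgroup. \newline

We recall the adelic meaning of $\kappa$ from \cite{Ku,KP}. The group $\SL_2$ over the finite adeles has a threefold central extension in which the preimages of distinct local groups commute. This extension contains $\SL_2(K)$, and it splits over the closure of $\Gamma(3)$ by a homomorphism $\iota$. It acts on the right on the functions which are $\kappa$-automorphic for some congruence subgroup, and
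\[ (F|\gamma)(g)=F(\gamma g)\quad(\gamma\in\SL_2(K)),\qquad F|\gamma=\kappa(\gamma)\,F|\iota(\gamma)\quad(\gamma\in\Gamma(3)). \]
We denote by $\mathcal{U}$ the preimage of $\prod_{\mathfrak{p}\mid q}\SL_2(\OO_{\mathfrak{p}})$. Each $\sigma\in\SL_2(\OO)$ is the product of an element $\sigma_q\in\mathcal{U}$ and the image under $\iota$ of its component away from $q$. \newline

Let $\Theta$ be the complex conjugate of the cubic theta function, and put $\mathcal{K}(y)=|y|K_{1/3}(4\pi|y|/\sqrt3)$. The letter $\delta$ denotes elements of $K^\times$ which are units at all primes not dividing $q$.

\begin{lemma}[Patterson]\label{theta}
The function $\Theta$ is right $\SU(2)$-invariant and $\kappa$-automorphic for $\Gamma(3)$. For $\sigma\in\SL_2(\OO)$,
\[ \Theta(\sigma\bn(z)g_v)=c_\sigma v^{2/3}+\sum_{\delta}\sum_{n\in\II}t_\sigma(\delta,n)\frac{\vartheta(n)}{\Nm(\delta n)^{1/2}}\mathcal{K}(\delta nv)e(-\delta nz). \]
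Here $t_\sigma(\delta,\cdot)$ is tame, with a period independent of $\delta$. It is $O((\Nm\delta)^{1/6})$ and vanishes unless $9\delta\in\OO$. The function $t_1(1,\cdot)$ is a non-zero multiple of a character.
\end{lemma}

\begin{proof}
This is read off from Theorem 8.1 and Table III of \cite{Pa}; see also Section 5 and Appendix A of \cite{DR}. The primes dividing $q$ are split off from the Gauss sums by twisted multiplicativity.
\end{proof}

Finally, we need the functional equation of the cubic Eisenstein series. Let $\qq$ be a large power of $q$. Let $\mathcal{P}$ be smooth, $\kappa$-automorphic for $\Gamma(\qq)$ and rapidly decreasing at the cusps. For $\sigma\in\SL_2(\OO)$, let $\mathcal{P}_\sigma(g)$ be the mean of $\mathcal{P}(\sigma\bn(z)g)$ over $z\in\mathbb{C}/\qq\OO$. For an $\SU(2)$-finite function $\Phi$ on $\SU(2)$ and $\Re s>1$, put
\[ I(s;\sigma,\Phi)=\int_0^\infty\int_{\SU(2)}\mathcal{P}_\sigma(g_vk)\Phi(k)v^{2s-2}\,\dif k\,\frac{\dif v}v. \]

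\begin{lemma}\label{eis}
Given $\qq$ and $\Phi$, there are a function $B$ and finitely many triples $(B_i,\sigma_i,\Phi_i)$ such that, for all $\mathcal{P}$ and all $Z>0$,
\[ \int_{(2)}B(s)I(s;1,\Phi)Z^s\,\dif s=\sum_i\int_{(2)}B_i(s)I(s;\sigma_i,\Phi_i)Z^{1-s}\,\dif s. \]
The functions $B$ and $B_i$ are entire and decrease rapidly in vertical strips, and $B(s)\ne0$ for $1/2<\Re s<2/3$. Each $\Phi_i$ transforms on the left by a character of the diagonal subgroup of $\SU(2)$.
\end{lemma}

\begin{proof}
By unfolding, $I(s;\sigma,\Phi)$ is the integral of $\mathcal{P}$ against an Eisenstein series with multiplier $\ov\kappa$. Let $\sigma$ run over the cusps and $\Phi$ over a basis of weight vectors for the $\SU(2)$-types involved. The resulting vector $\mathbf{I}(s)$ is meromorphic and satisfies $\mathbf{I}(s)=\mathbf{S}(s)\mathbf{I}(1-s)$, where $\mathbf{S}$ is the scattering matrix \cite[IV.1]{MW}.

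By the computation of the constant terms \cite{Ku,KP}, the entries of $\mathbf{S}$ are finite sums of terms
\[ r(s)L^q(6s-3,\psi)/L^q(6s-2,\psi). \]
Here $\psi$ is a Hecke character, and the superscript removes the Euler factors at $q$. The factor $r(s)$ is a product of local intertwining integrals at $\infty$ and at the primes $\mathfrak{p}\mid q$. These are rational in $s$ or in $(\Nm\mathfrak{p})^{-s}$, and holomorphic for $\Re s>1/2$. By the Maass-Selberg relations, $\mathbf{I}(s)$ has finite order in vertical strips in $\Re s\ge1/2$, and its only possible pole there is at $2/3$.

Let $B$ be the product of all the denominators, a high power of $(3s-1)(2s-1)(3s-2)$, and $\exp(s^{4m+2})$ with $m$ large. We move the integral on the left to $\Re s=1/2$, apply the functional equation, replace $s$ by $1-s$ and move back. The $B_i(s)$ are linear combinations of entries of $B(1-s)\mathbf{S}(1-s)$.
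\end{proof}

\section{The Coefficients $C(n,h)$}

In this section we define the corrected form of $\lambda(n)\vartheta(n)\chi_h(n)$. Whittaker functions are taken with respect to the character of the adeles modulo $K$ whose component at infinity is $e(\cdot)$. Its component $e_p$ at $p$ has conductor $\OO_p$. Let $W_{p,0}$ be the spherical Whittaker function of $\pi$ at $p$. Thus $W_{p,0}(\ba(p^m))$ equals $\lambda(p^m)P^{-m/2}$ for $m\ge0$ and vanishes for $m<0$. \newline

For $j\ge1$ define numbers $c_t$ by $\sum_{t\bmod p}c_te_p(yt/p)=\chi_p^j(y)$ for $y\in\OO_p$, and put
\[ W_{p,j}(g)=\sum_{t\bmod p}c_tW_{p,0}(g\,\bn(t/p)). \]
Then $W_{p,j}(\ba(y))$ equals $\chi_p^j(y)$ on $\OO_p^\times$ and vanishes elsewhere. The function $W_{p,j}$ is right invariant under $\bn(\OO_p)$, $\bn^-(p^2\OO_p)$ and the scalar units. Since a vector is determined by its Kirillov function, we also have $W_{p,j}(g\ba(x))=\chi_p^j(x)W_{p,j}(g)$ for $x\in\OO_p^\times$. \newline

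For a Hecke character $\psi$ unramified outside $q$ and for $n,h\in\II$, we define
\begin{equation}\label{Cdef}
C(n,h)=C_\psi(n,h)=\sum_{\substack{\nu r^2=n\\ rr'=h^2}}\psi(r)\,\Nm r\prod_{p\mid(r,r')}\Big(1-\frac1P\Big)\ \vartheta(\nu)(\Nm\nu)^{1/2}\prod_{p\mid\nu h}J_p,
\end{equation}
where $\nu,r,r'\in\II$ and
\[ J_p=\int_{\OO_p^\times}\chi_p^{2k}(x)\,W_{p,j}\big(\ba(\nu)\bn^-(r'x)\big)\,\dif x,\qquad p^k\,\|\,r,\quad p^j\,\|\,h. \]
The measure has total mass $1$. The term $r=1$ in \eqref{Cdef} is $\lambda(n)\vartheta(n)\chi_h(n)$.

\begin{lemma}\label{Clemma}
Let $a,j$ be the exponents of $p$, and $a',j'$ those of $p'$, in $n,h$. Then
\begin{equation}\label{twisted}
C(n,h)=\prod_pC(p^a,p^j)\prod_{p\neq p'}\chi_p(p')^{2aa'+ja'},
\end{equation}
the second product being over ordered pairs. We have $C(1,p^j)=1$ and $C(p^a,1)=\lambda(p^a)\vartheta(p^a)$. For $a\ge1$ the following hold.
\begin{enumerate}
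\item $C(p^a,p)=0$ unless $a=2$, and $C(p^2,p)\ll P^{1/2}$.
\item If $j\ge2$, then $C(p^a,p^j)=0$ unless $a\ge6$, and $C(p^a,p^j)\ll a^2P^{(a+1)/2}$.
\item For $j\ge a$, the value $C(p^a,p^j)$ is independent of $j$, and it is $0$ unless $6\mid a$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $\nu=p^m\nu_1$, $r=p^kr_1$ and $h=p^jh_1$ with $p\nmid\nu_1r_1h_1$. We use $\ba(\nu_1)\bn^-(y)=\bn^-(y/\nu_1)\ba(\nu_1)$ and rescale $x$. This shows that $J_p$ is $\chi_p^j(\nu_1)\chi_p^{2k}(\nu_1r_1h_1)$ times its value at $(\nu,r,h)=(p^m,p^k,p^j)$. Together with Lemma~\ref{gauss}(3) for $\vartheta$, this gives $\chi_p(p')$ the exponent $2mm'+jm'+2k(m'+k'+j')$. Even powers of $\chi_p(p')$ are symmetric in $p$ and $p'$. With $a=m+2k$ we have
\[ 4mm'+2(km'+k'm)+4kk'+2(kj'+k'j)\equiv4aa'+2(jk'+j'k)\pmod 6, \]
and \eqref{twisted} follows.

Now let $j\ge1$ and $m\ge0$. Put $w_m=W_{p,0}(\ba(p^m))$ and $\mathcal{W}(y)=W_{p,j}(\ba(p^m)\bn^-(y))$. Note that $\sum_tc_t=0$, $|c_0|\le1$, and $|c_t|\le P^{-1/2}$ for $t\neq0$. For a unit $x$, the Iwasawa decomposition of $\bn^-(y)\bn(t/p)$ gives
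\begin{align*}
\mathcal{W}(y)&=\mathbf{1}_{m=0}&&\text{if }p^2\mid y,\\
\mathcal{W}(px)&=\sum_{t\not\equiv-1/x}c_t\,e_p\Big(\frac t{p(1+xt)}\Big)&&\text{if }m=0,\\
\mathcal{W}(px)&=c_{-1/x}\,(\omega(p)w_{m-2}-w_m)&&\text{if }m\ge1,\\
\mathcal{W}(x)&=c_0\,(w_m-\ov\omega(p)w_{m+2}).
\end{align*}
In every case $\mathcal{W}\ll(m+1)P^{(1-m)/2}$. As $|\vartheta(p^m)|\le P^{m/6}$, this proves the bound in (2). If $k\le2j-2$, then $J_p$ is $1$ when $m=0$ and $3\mid k$, and is $0$ otherwise. If $k\ge2j-1$ and $j\ge2$, then $a\ge6$. The rest of (2) and all of (3) follow.

For $j=1$ we have $c_t=c_1\ov\chi_p(t)$ with $|c_1|=P^{-1/2}$. The terms with $k=2$ vanish because $c_0=0$. Those with $k=1$ and $m\ge1$ vanish because $\chi_p^3$ is not principal. For $k=1$ and $m=0$ we replace $t$ by $t/x$ and find
\[ J_p=c_1\sum_{t\not\equiv0,-1}\ov\chi_p(t)\int_{\OO_p^\times}\chi_p^3(x)\,e_p\Big(\frac t{px(1+t)}\Big)\dif x\ll\frac1P\Big|\sum_t\chi_p^2(t)\chi_p^3(1+t)\Big|=P^{-1/2}. \]
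This proves (1).
\end{proof}

\section{A Summation Formula for $C(n,h)$}

We call $V(x)=\frac1{2\pi i}\int_{(2)}\tilde V(s)x^{-s}\dif s$ \emph{admissible} if $\tilde V$ is holomorphic for $\Re s>1/2$ and decreases rapidly in closed vertical strips there. Then
\begin{equation}\label{adm}
x^jV^{(j)}(x)\ll_{j,\sigma}x^{-\sigma}\qquad\text{for all }j\ge0\text{ and }\sigma>1/2.
\end{equation}

\begin{theorem}\label{sumformula}
Let $\pi$ be tempered, let $1/2<\Re s_0<2/3$, and fix a power of $q$. There are a Hecke character $\psi$ and an admissible $V$ with $\tilde V(s_0)\ne0$ such that the following holds. If $c$ is a function on $\II$ which is periodic modulo that power of $q$, then
\[ \sum_{n\in\II}C_\psi(n,h)c(n)V\Big(\frac{\Nm n}Y\Big)=\frac Y{(\Nm h)^2}\sum_i\sum_{n\in\II}C_{\psi_i}(n,h)c_i(n,h)\,\xi\Big(\frac n{h^2}\Big)^{k_i}V_i\Big(\frac{Y\,\Nm n}{(\Nm h)^4}\Big) \]
for all $h\in\II$ and $Y>0$. The sum over $i$ is finite. The Hecke characters $\psi_i$, tame functions $c_i$, integers $k_i$ and admissible functions $V_i$ do not depend on $h$ or $Y$.
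\end{theorem}

\begin{proof}
Let $W_\infty$ be an $\SU(2)$-finite Whittaker function of $\pi$ at infinity, and $W_q$ a Whittaker function at the primes dividing $q$. Both are chosen at the end. Take the vector of $\pi$ with Whittaker function $W_\infty W_q\prod_pW_{p,j}$, where $p^j\,\|\,h$, and let $f_h$ be its restriction to $\SL_2(\mathbb{C})$. Let $\qq$ be a power of $q$, so large that the principal congruence subgroup of level $\qq$ fixes $W_q$ and lifts under $\iota$ to a normal subgroup of $\mathcal{U}$. Put $\Gamma=\Gamma(\qq)$.

If $\gamma=\mat{a_1}{a_2}{a_3}{a_4}\in\Gamma$ and $h^2\mid a_3$, then
\[ f_h(\gamma g)=\chi_h^2(a_4)f_h(g)=(h/a_4)_3\,f_h(g). \]
So $F=f_h\Theta$ has multiplier $(ha_3/a_4)_3$ on this group. Put $\mathbf{t}=\diag(h,h^{-1})$. Conjugation $\gamma\mapsto\mathbf{t}^{-1}\gamma\mathbf{t}$ multiplies $a_3$ by $h^2$, and $h^3$ is a cube. Therefore $F(\mathbf{t}^{-1}g)$ is $\kappa$-automorphic for the subgroup $\Gamma^0\subseteq\Gamma$ defined by $h^2\mid a_2$. Its trace
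\[ \mathcal{P}(g)=\sum_{\gamma\in\Gamma^0\backslash\Gamma}\ov\kappa(\gamma)F(\mathbf{t}^{-1}\gamma g) \]
is $\kappa$-automorphic for $\Gamma$, a group which does not depend on $h$. It is rapidly decreasing because $f_h$ is a cusp form. \newline

\emph{The constant term at infinity.} The cosets $\Gamma^0\gamma$ correspond to the points $(a_1:a_2)$ of the projective line modulo $h^2$. Put $r=(a_1,h^2)$ and $r'=h^2/r$. The number of cosets with a given $r$ is $\Nm r'\prod_{p\mid(r,r')}(1-1/P)$. We choose $\gamma$ with $a_1=ra_1'$ and $(a_1',h)=1$, and then $z\in\qq\OO$ with $a_1'z\equiv a_2\bmod r'$. This gives
\[ \mathbf{t}^{-1}\gamma=\gamma'\begin{pmatrix}r/h&z/h\\0&h/r\end{pmatrix},\qquad\gamma'=\begin{pmatrix}a_1'&a_2'\\r'a_3&a_4'\end{pmatrix}\in\Gamma(3), \]
with $\gamma'\equiv\diag(r^{-1},r)\bmod\qq$.

The Fourier coefficient of $f_h(\gamma'g)$ at $y\in K^\times$ is $W_\infty(\ba(y)g)$ times the finite Whittaker functions evaluated at $\ba(y)\gamma'^{-1}$. By Lemma~\ref{theta}, only $y=\delta\nu$ with $\nu\in\II$ contribute to the constant term of $F(\gamma'g)$. Put $x=-a_1'a_3$. Then
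\[ \gamma'^{-1}=a_1'\,\bn(-a_2'/a_1')\,\bn^-(r'x)\,\ba(a_1'^{-2}), \]
so the factor at a prime $p\mid h$ is $\chi_p^{-2j}(a_1')W_{p,j}(\ba(y)\bn^-(r'x))$. The function $\Theta$ contributes the multiplier $\kappa(\gamma')$. By cubic reciprocity and $rr'h=h^3$, the residue symbols combine to
\[ \ov\kappa(\gamma)\kappa(\gamma')\ov\chi_h^{\,2}(a_1')=\Big(\frac{a_3}r\Big)_3\ov{\Big(\frac{r'h}{a_1'}\Big)}_3=\Big(\frac xr\Big)_3. \]

Conjugating $\gamma$ by $\ba(t)$ modulo a high power of $h$, with $(t,h)=1$, permutes the cosets with a given $r$ and multiplies $x$ by $t$. We may therefore average $x$ over the units at each $p\mid r$. At the other primes dividing $h$, the value of $x$ does not matter. This produces the integrals $J_p$, with $\delta\nu$ in place of $\nu$. As in Lemma~\ref{Clemma}, the presence of $\delta$ multiplies their product by $\chi_h(\delta)\chi_r^2(\delta)$. This factor is tame in $h$ and $r$, with a period independent of $\delta$.

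At $q$ and at infinity, the matrices $\diag(r,r^{-1})$ and $\diag(r/h,h/r)$ change $y$ into $yr^2$ and $yr^2/h^2$ respectively. Together they produce the factor $\omega(r)\omega_\infty(h)$. We put $n=\nu r^2$ and expand the tame dependence on $r$ into characters. For $\sigma=1$ and $k\in\SU(2)$ the result is
\begin{multline}\label{const}
\mathcal{P}_\sigma(g_vk)=\omega_\infty(h)(\Nm h)^2\sum_i\sum_\delta b_i(\delta)\sum_{n\in\II}\frac{C_{\psi_i}(n,h)c_i(n,h)}{\Nm(\delta n)}\\
\times W_\infty\Big(\ba\Big(\frac{\delta nv}{h^2}\Big)k\Big)\,\mathcal{K}\Big(\frac{\delta nv}{h^2}\Big).
\end{multline}
Here $i$ runs over a finite set, the $c_i$ are tame, and $b_i(\delta)$ is independent of $h$ and vanishes unless $9\delta\in\OO$. As $\pi$ is tempered, $W_q(\ba(\delta n))\ll(\Nm\delta)^{-1/2+\eps}$, so that $b_i(\delta)\ll(\Nm\delta)^{1/6+\eps}$. \newline

\emph{The other cusps.} The trace defining $\mathcal{P}$ is a sum of translates by elements supported away from $q$, so it commutes with $\mathcal{U}$. Also $\mathcal{P}|\sigma=\mathcal{P}|\sigma_q$. Hence $\mathcal{P}|\sigma$ is obtained by the same construction from $F|\mathbf{u}$, where $\mathbf{u}=\mathbf{t}^{-1}\sigma_q\mathbf{t}\in\mathcal{U}$. Modulo the normal subgroup fixed above, $\mathbf{u}$ depends only on $\sigma$ and on $h\bmod\qq$.

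Passing to $F|\mathbf{u}$ replaces $W_q$ by a translate and $\Theta$ by $\Theta'=\Theta|\mathbf{u}$. By strong approximation, $\Theta'$ is a root of unity times one of the functions in Lemma~\ref{theta}. Moreover $\Theta'|\gamma'=\kappa(\gamma')\,\Theta'|\iota(\gamma')$, and $\Theta'|\iota(\gamma')$ is another such function, depending only on $\Theta'$ and $r\bmod\qq$. The computation above therefore applies, and \eqref{const} holds for every $\sigma$, with data depending on $\sigma$. \newline

\emph{Conclusion.} Suppose that $\Phi$ transforms on the left by a character of the diagonal subgroup, and put $W^\Phi(y)=\int W_\infty(\ba(y)k)\Phi(k)\,\dif k$. Then $W^\Phi(y)=\xi(y)^{k_\Phi}W^\Phi(|y|)$ for an integer $k_\Phi$. The integral
\[ Z_\Phi(s)=\int_0^\infty W^\Phi(v)\mathcal{K}(v)v^{2s-2}\frac{\dif v}v \]
converges absolutely for $\Re s>1/6$, and so does $\sum_\delta b_i(\delta)\xi(\delta)^{k_\Phi}(\Nm\delta)^{-s}$. By \eqref{const},
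\begin{equation}\label{Iformula}
I(s;\sigma,\Phi)=\omega_\infty(h)(\Nm h)^{2s}Z_\Phi(s)\sum_{i,\delta,n}\frac{b_i(\delta)C_{\psi_i}(n,h)c_i(n,h)}{\Nm(\delta n)^s}\,\xi\Big(\frac{\delta n}{h^2}\Big)^{k_\Phi}.
\end{equation}

The Kirillov models contain all smooth functions of compact support \cite{JL}. We choose $W_q$ so that $W_q(\ba(y))=c(y)/t_1(1,y)$ on the units $y\equiv1\bmod3$, and $W_q(\ba(y))=0$ elsewhere. For $\sigma=1$ only $\delta=1$ then occurs, and $\Theta|\iota(\gamma')=\Theta$. The quotient $t_1(1,\nu)/t_1(1,n)$ is a character of $r$. So the coefficient in \eqref{Iformula} is exactly $C_\psi(n,h)c(n)$, with $\psi$ independent of $c$. The functions $c$ form a space of finite dimension, so one $\qq$ serves for all of them.

The functional $W\mapsto\int_{\mathbb{C}^\times}W(\ba(y))\mathcal{K}(y)(\Nm y)^{s_0-1}\dif^\times y$ is continuous and non-zero on smooth Whittaker functions. It is therefore non-zero on an $\SU(2)$-finite $W_\infty$ with $W_\infty(\ba(y))$ radial. Choose $\Phi$ with $W^\Phi(y)=W_\infty(\ba(y))$, so that $Z_\Phi(s_0)\neq0$. We insert \eqref{Iformula} into Lemma~\ref{eis} with $Z=Y/(\Nm h)^2$. The theorem follows with $\tilde V=BZ_\Phi$, the sums over $\delta$ being absorbed into the $\tilde V_i$.
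\end{proof}

\section{A Mean Value Estimate for Powers of Dirichlet Polynomials}

We first prove a large sieve inequality for a family with a sextic and a cubic parameter.

\begin{lemma}\label{sieve}
Let $H,L,M\ge1$, and let $\alpha$ be supported on $m\in\II$ with $\Nm m\le M$. Let $h$ and $l$ run over the square-free elements of $\II$ with $\Nm h\asymp H$ and $\Nm l\asymp L$. Then
\[ \sum_{h,l}\Big|\sum_m\alpha(m)\ov\chi_m(h)\chi_m^2(l)\Big|^2\ll(HLM)^\eps\big(M+M^{5/6}(HL)^{1/3}+H^{3/2}L^2\big)\|\alpha\|^2. \]
\end{lemma}

\begin{proof}
We fix the class of $h$ modulo $4$. By reciprocity and duality it suffices to prove the corresponding bound for
\[ \sum_{m\in\OO}W\Big(\frac m{\sqrt M}\Big)\Big|\sum_{h,l}c(h,l)\chi_h(m)\ov\chi_l^{\,2}(m)\Big|^2. \]
We open the square and fix $l,l'$, with least common multiple $r$. We also fix $h_0=(h,r)$ and $h_0'=(h',r)$, for which there are $O(L^\eps)$ choices. The character $\psi=\chi_{h_0}\ov\chi_{h_0'}\ov\chi_l^{\,2}\chi_{l'}^2$ modulo $r$ is non-trivial at every prime dividing exactly one of $l,l'$. So its conductor $r_0$ is divisible by $r/(l,l')$.

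We apply Lemma~\ref{poisson} to the sums over $h/h_0$ and $h'/h_0'$, with $U=M$ and $N_1,N_2\ll H$. Put $N_i'=N_i/\Nm d$. The dual length is $H'\asymp N_1'N_2'\Nm(fr_0)/M$, and Lemma~\ref{halasz} gives
\[ \frac{T(b_{dd'},H')}{N_1'}\ll(HLM)^\eps\bigg(\Big(\frac{H^2\Nm(fr_0)}M\Big)^{1/6}+\frac{H^{3/2}\Nm(fr_0)}M\bigg)\|b_{dd'}\|^2. \]
The same holds for $b'$ and $N_2'$. We sum over $d,d',f$ by Cauchy's inequality and the divisor bound. The pair $l,l'$ is then seen to contribute
\[ \ll(HLM)^\eps\Big(\mathbf{1}_{l=l'}M+\frac{M^{5/6}H^{1/3}}{(\Nm r_0)^{1/3}}+H^{3/2}L\Big)\|c(\cdot,l)\|\,\|c(\cdot,l')\|. \]
Since $\sum_{l'}\Nm(r/(l,l'))^{-1/3}\ll L^{1/3+\eps}$ for each $l$, the lemma follows.
\end{proof}

The next theorem is useful to us because $17/24>2/3$.

\begin{theorem}\label{meanvalue}
Let $\mathcal{M}(u)=\sum a(n)\chi_n(u)$, where $n$ runs over the elements of $\II$ with $\Nm n\le X$, and $|a(n)|\le(\Nm n)^{-1/2}$. If $X\ge1$, $k\ge0$ is an integer and $X^k\le U^{17/24}$, then
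\[ \sum_{0<\Nm u\le U}|\mathcal{M}(u)|^{2k}\ll_kU^{1+\eps}X^2. \]
\end{theorem}

\begin{proof}
We may assume that $k\ge1$. By a \emph{product sequence} of length $N=X_1\cdots X_k$ we mean a sequence $b=\mu^2\cdot(a_1*\dots*a_k)$ on $\II$, where $a_i$ is supported on $X_i/2<\Nm n\le X_i$, $|a_i(n)|\le(\Nm n)^{-1/2}$ and $1\le X_i\le X$. Such a sequence has $\|b\|\ll N^\eps$. We first claim that
\begin{equation}\label{Tbound}
T(b,H)\ll(HN)^\eps X^2\big(N+H^{17/10}\big).
\end{equation}

Write $h=h_1h_2$, where $h_1$ is the product of the primes $p$ with $p\,\|\,h$. Consider the range $\Nm h_i\asymp H_i$, with $H_i\ge1$ and $H_1H_2\ll H$. It contains $O(H_2^{1/2})$ values of $h_2$. Put $L_0=H_2^{1/2}H^{1/10}$. If $N\le L_0$, the range contributes $\ll H_2^{1/2}H_1N^{1+\eps}\ll H^{11/10+\eps}$ trivially.

Otherwise some partial product $L=X_1\cdots X_i$ lies in $[L_0,XL_0]$. By Lemma~\ref{gauss},
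\[ b(n)\upsilon(n)\tau_1(n)=\sum_{ml=n}\alpha(m)\alpha'(l)R(m,l)\chi_m^2(l), \]
where $m$ and $l$ are square-free, $\Nm m\le N/L$, $\Nm l\asymp L$ and $\|\alpha\|,\|\alpha'\|\ll N^\eps$. The factor $\chi_m^2(l)$ enforces $(m,l)=1$. We fix $h_2$ and the class of $l$ modulo $4$, apply Cauchy's inequality in $l$, and use Lemma~\ref{sieve}. Up to a factor $(HN)^\eps$, the range contributes
\[ \ll H_2^{1/2}\Big(\frac NL+\frac{N^{5/6}H_1^{1/3}}{L^{1/2}}+H_1^{3/2}L^2\Big)\ll N+N^{5/6}H^{17/60}+H^{17/10}X^2. \]
The middle term is at most $N+H^{17/10}$. This proves \eqref{Tbound}. \newline

Next let $N\le U^{17/24}$. The sequence $b_d$ is $(\Nm d)^{-1/2}$ times a sum of $O(U^\eps)$ product sequences of length $N/\Nm d$. We apply Lemma~\ref{poisson} with $r=1$ and $b'=b$. As $f\mid d$, we have $H\ll N^2/(U\,\Nm d)$, and hence $H^{17/10}\ll N/\Nm d$. So \eqref{Tbound} gives
\begin{equation}\label{msq}
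\sum_{0<\Nm u\le U}\Big|\sum_nb(n)\chi_n(u)\Big|^2\ll U^{1+\eps}X^2\Big(1+\sum_{\Nm(dd')\le N}\ \sum_{f\mid d}\frac1{\Nm(dd'f)}\Big)\ll U^{1+\eps}X^2.
\end{equation}

Finally, we expand $\mathcal{M}(u)^k$ and split each factor dyadically. We write each index as $dn$, with $d$ square-full, $n$ square-free and $(d,n)=1$. For fixed $d$, the coefficient of $\chi_d(u)\chi_n(u)$ is $(\Nm d)^{-1/2}$ times a sum of $O(U^\eps)$ product sequences of length at most $X^k$. The sum of $(\Nm d)^{-1/2}$ over the square-full $d$ of norm at most $U$ is $O(U^\eps)$. The theorem follows from \eqref{msq} and Minkowski's inequality.
\end{proof}

\section{Estimation of M\"obius Sums on Average}

\begin{lemma}\label{mobius}
Let $\psi$, $m$, $V$ and $t$ be as in Lemma~\ref{lind}, and put
\[ S(u)=\sum_{n\in\II}\mu(n)\lambda(n)\psi(n)\ov\chi_n(mu)(\Nm n)^{it}V(\Nm n/N). \]
For $U\ge1$ and $N\gg1$ we have
\[ \sum_{0<\Nm u\le U}|S(u)|\ll(UN\,\Nm m)^\eps(1+|t|)^A\big(UN^{1/2}+U^{31/48}N^{3/4}+U^{1/6}N\big). \]
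\end{lemma}

\begin{proof}
We may assume that $N$ is large and that $V$ is supported in $(0,1]$. Fix a small $\eta>0$. Put $X=(UN)^\eta$, and let $J$ be the least integer with $X^J\ge N$. Thus $J\le1+1/\eta$. Let $\mathcal{L}(s)$ be the product of Lemma~\ref{lind} with $mu$ in place of $m$. Let $M(s)$ be the part of the Dirichlet series $1/\mathcal{L}(s)$ with $\Nm n\le X$. As in Heath-Brown's identity \cite{HB1}, the series
\[ \frac1{\mathcal{L}}-M\sum_{j<J}(1-\mathcal{L}M)^j=\frac{(1-\mathcal{L}M)^J}{\mathcal{L}} \]
has no terms with $\Nm n\le N$. We use this in the Mellin integral for $S(u)$ and move the contour to $\Re s=1/2+\eps$. By Lemma~\ref{lind}(2),
\[ S(u)\ll N^{1/2}(UN\,\Nm m)^\eps(1+|t|)^A\int_{-\infty}^\infty\big(1+|\mathcal{M}_y(u)|^J\big)\frac{\dif y}{1+y^2}, \]
where each $\mathcal{M}_y$ is a polynomial as in Theorem~\ref{meanvalue}.

Fix $y$, and let $\mathcal{R}$ be the set of $u$ with $0<\Nm u\le U$ and $|\mathcal{M}_y(u)|>X^{1/4+\eta}$. Lemma~\ref{halasz}, with $\eps$ small in terms of $\eta$, shows that $|\mathcal{R}|\ll U^{1/6}X$. Since $\mathcal{M}_y(u)\ll X^{1/2}$, we get
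\[ \sum_{u\in\mathcal{R}}|\mathcal{M}_y(u)|^J\ll U^{1/6}N^{1/2}X^{3/2}. \]
Let $k$ be the largest integer with $X^k\le U^{17/24}$. Then $X^{J-2k}\le NX^3U^{-17/12}$. Outside $\mathcal{R}$ we have
\[ |\mathcal{M}_y(u)|^J\le1+|\mathcal{M}_y(u)|^{2k}\max(1,X^{J-2k})^{1/4+\eta}. \]
By Theorem~\ref{meanvalue}, these $u$ contribute $\ll(UN)^{O(\eta)}(U+U^{31/48}N^{1/4})$. The lemma follows on taking $\eta$ small.
\end{proof}

\section{Transformation of $\Sigma(H,N,L)$}

For $h\in\OO$ prime to $q$, let $h^*$ be its primary associate. For $n,l\in\II$ with $l$ square-free, put
\[ \mathcal{C}(n,l,h)=C(n,h^*)\,\tau_1(l)\,\ov\chi_l(h). \]
We consider sums of the form
\begin{equation}\label{Sigma}
\Sigma(H,N,L)=\sum_{(h,q)=1}\ \sum_{n,l}c(n,l,h)\,\mathcal{C}(n,l,h)\,\Omega(n,l,h),
\end{equation}
where $H,N,L\ge1$, $c$ is tame, and
\[ \Omega(n,l,h)=\xi(n)^{k_1}\xi(h)^{k_2}\,\Omega_0\Big(\frac{\Nm n}N,\frac{\Nm l}L,\frac{\Nm h}H\Big). \]
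Here $k_1,k_2$ are fixed integers, and $\Omega_0$ is supported in $[1/2,2]^3$ with each derivative $O(1)$. Define the tame functions
\[ c_1(n,h)=R(n,h^*)\chi_n(h^*/h),\qquad c_2(n,l)=\varpi(n)R(n,l)\ov\chi_n(4)\chi_l(-1). \]
Let $\qq$ be a power of $q$ which is a period of $c$, $c_1$ and $c_2$. In this section $a$, $i$, $j$ and $b$ denote the exponents of $p$ in $n$, $l$, $h$ and $u$. For $a+i\ge1$ put
\[ F_p(h)=C(p^a,p^j)R(p,p)^{aj}\tau_1(p)^i\chi_p^{a-i}(h/p^j), \]
except that $F_p(h)=0$ if $i=1$ and $j\ge1$. By Lemma~\ref{Clemma}(3), $F_p$ has period $p^{a+i}$. We set $D_p(0,0,b)=1$ and
\[ D_p(a,i,b)=\frac{\chi_p(4)^a\chi_p(-1)^iR(p,p)^{ai}}{\varpi(p^a)P^{(a+i)/2}}\sum_{h\bmod p^{a+i}}F_p(h)\,e\Big(\frac{hp^b}{p^{a+i}}\Big). \]
Finally, let
\[ D(n,l,u)=\prod_{p\mid nl}D_p(a,i,b)\chi_p^{i-a}(u/p^b)\quad(u\ne0),\qquad D(n,l,0)=\prod_{p\mid nl}D_p(a,i,a+i). \]

\begin{lemma}\label{transform}
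With the Fourier transform taken in the last variable, we have
\[ \Sigma(H,N,L)=\sum_{u\in\OO}\sum_{n,l}c^*(n,l,u)\frac{D(n,l,u)}{\Nm(nl)^{1/2}}\,\hat\Omega\Big(n,l,\frac u{\qq nl}\Big), \]
where $c^*$ is the tame function
\[ c^*(n,l,u)=\frac{c_2(n,l)}{\Nm\qq}\sum_{\substack{h\bmod\qq\\(h,q)=1}}c(n,l,hnl)\,c_1(n,hnl)\,e\Big(\frac{hu}\qq\Big). \]
\end{lemma}

\begin{proof}
By \eqref{twisted} and Lemma~\ref{gauss},
\[ \mathcal{C}(n,l,h)=c_1(n,h)\prod_{p\neq p'}\chi_p(p')^{2aa'+ii'}\prod_{p\mid nl}F_p(h). \]
We apply Poisson summation modulo $\qq nl$ and factor the complete sum by the Chinese remainder theorem. Let $u\ne0$. We have $F_p(xh)=\chi_p^{a-i}(x)F_p(h)$ for $p\nmid x$, and $\qq$ is a sixth power. So the factor at $p$ is the sum occurring in $D_p(a,i,b)$, multiplied by $\chi_p^{i-a}(u/p^b)\chi_p^{a-i}(nl/p^{a+i})$. The total exponent of $\chi_p(p')$ is now
\[ 2aa'+ii'+(a-i)(a'+i')=3aa'+ai'-ia'. \]
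Hence the two orderings of a pair $p,p'$ together contribute $R(p,p')^{aa'+ai'+a'i}$. By Lemma~\ref{gauss}(4), the product of these signs over all pairs is
\[ \varpi(n)R(n,l)\prod_p\varpi(p^a)^{-1}R(p,p)^{ai}. \]
This gives the stated term. For $u=0$ the factor at $p$ vanishes unless $a\equiv i\bmod6$, and then the same computation applies.
\end{proof}

By Lemma~\ref{gauss}(5), $D_p(1,0,0)=-\lambda(p)\xi(p)$. Also $D_p(0,1,0)=1$, and $D_p(1,0,b)=D_p(0,1,b)=0$ for $b\ge1$. We may therefore define numbers $E_p(a,i,b)$ for $a\ge1$ by
\begin{multline}\label{local}
\sum_{a,i}D_p(a,i,b)\chi_p^{i-a}(u/p^b)x^ay^i=\big(1-\lambda(p)\xi(p)\ov\chi_p(u)x\big)\big(1+\chi_p(u)y\big)\\
+\sum_{a\ge1}\sum_iE_p(a,i,b)\chi_p^{i-a}(u/p^b)x^ay^i.
\end{multline}
Explicitly, $E_p(1,0,b)=0$, $E_p(1,1,0)=D_p(1,1,0)+\lambda(p)\xi(p)$, and $E_p=D_p$ otherwise.

\begin{lemma}\label{Ebound}
The sum $\sum_{a,i,b}|E_p(a,i,b)|P^{-a\sigma-it-bz}$ is $O(P^{-1})$ at $(\sigma,t,z)=(\frac12,\frac12,1)$. It is $O(P^{-13/12})$ at each of the points
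\[ (\tfrac34,\tfrac12,\tfrac{31}{48}),\qquad(1,\tfrac34,\tfrac16),\qquad(\tfrac{49}{50},\tfrac9{10},\tfrac4{25}). \]
\end{lemma}

\begin{proof}
We group the $h$ in the definition of $D_p$ by their exponent $j$, counting the class $h\equiv0$ as $j=a+i$. One group contributes at most $P^{(a+i)/2-j}|C(p^a,p^j)|$ if $b\ge a+i-j$. It contributes at most $P^{-1/2}$ times this if $b=a+i-j-1$, and nothing for smaller $b$. After summation over $b$, its share of the weighted sum is
\[ \ll|C(p^a,p^j)|\,P^{-a(\sigma+z-1/2)-i(t+z-1/2)-j(1-z)+\max(0,z-1/2)}. \]
By Lemma~\ref{Clemma} and $\vartheta(p^2)=0$, only the first four cases of the table below occur. The last row is the extra term $\lambda(p)\xi(p)$ in $E_p(1,1,0)$. The columns give an upper bound for the exponent of $P$ at the four points, in the order stated and for the least admissible $a$.
\[ \begin{array}{l|cccc}
a=i=1,\ j=0&-3/2&-67/48&-13/12&-6/5\\
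a\ge3,\ j=0&-2&-2&-3/2&-7/5\\
a=2,\ i=0,\ j=1&-1&-3/2&-5/3&-8/5\\
a\ge6,\ i=0,\ 2\le j\le a&-2&-2&-2&-2\\
\text{extra term}&-1&-5/4&-7/4&-9/5
\end{array} \]
The sums over $a$ converge geometrically, because $\sigma+z-1/2\ge16/25$ at all four points.
\end{proof}

\section{Splitting and Estimation of $\Sigma(H,N,L)$}

For $y\ne0$ we have
\[ \hat\Omega(n,l,y)=H\xi(n)^{k_1}\xi(y)^{-k_2}\,\Omega_1\Big(\frac{\Nm n}N,\frac{\Nm l}L,H\,\Nm y\Big), \]
where $\Omega_1(x_1,x_2,x_3)$ and its derivatives with respect to the $\log x_j$ are $O((1+x_3)^{-A})$ for every $A$. We expand $c^*$ into characters of $n$ and $l$, with bounded coefficients depending on $u$. The part of $\Sigma(H,N,L)$ with $u\neq0$ then becomes a finite sum of terms in which $n$ and $l$ are weighted by fixed Hecke characters $\psi_1$ and $\psi_2$. \newline

In such a term we call $u$ \emph{principal} if $l\mapsto\psi_2(l)\chi_l(u)$ is principal. The principal $u$ lie in at most one coset of $K^{\times6}$. Let $\Sigma^\sharp$ be the total contribution of the principal $u$, and put $\Sigma^\flat=\Sigma(H,N,L)-\Sigma^\sharp$.

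\begin{lemma}\label{split}
Suppose that $\beta\ge49/50$, and put $Q=2HNL$. Then
\[ \Sigma^\sharp\ll Q^\eps H^{5/6}N^{\beta-1/3}L^{2/3}\qquad\text{and}\qquad\Sigma^\flat\ll Q^\eps\mathcal{E}(H,N,L), \]
where
\[ \mathcal{E}(H,N,L)=H(NL)^{1/2}+NL+H^{17/48}N^{43/48}L^{31/48}+H^{5/6}N^{2/3}L^{5/12}. \]
\end{lemma}

\begin{proof}
The number $D_p(a,i,a+i)$ vanishes unless $a\equiv i\bmod6$. By Lemma~\ref{Clemma}, it is $O(P)$ for $a=i=1$ and $O(a^2P^{a+i-3/2})$ for $a\ge6$. Hence $\sum|D(n,l,0)|\Nm(nl)^{-1-\eps}$ converges, and $u=0$ contributes $\ll Q^\eps H(NL)^{1/2}$.

Put $U=NL/H$. The terms with $\Nm u>Q^2$ are negligible. Let $V_0\in C_c^\infty(0,\infty)$ be equal to $1$ on $[1/2,2]$. We insert the factor $V_0(\Nm n/N)V_0(\Nm l/L)$ and separate $n$ and $l$ in $\Omega_1$ by Mellin inversion along the imaginary axes. This introduces $(\Nm n)^{it_1}(\Nm l)^{it_2}$ and a kernel
\[ \ll(1+|t_1|+|t_2|)^{-A}(1+\Nm u/U)^{-A}. \]
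All bounds below are polynomial in $t_1$ and $t_2$, so we suppress this dependence. By \eqref{local}, a set of values of $u$ contributes
\begin{equation}\label{expanded}
\ll\frac H{(NL)^{1/2}}\sum_u\Big(1+\frac{\Nm u}U\Big)^{-A}\sum_{n_1,l_1}|E(n_1,l_1,u_1)|\,|S_1|\,|S_2|.
\end{equation}
Here $l_1$ is a square-free divisor of $n_1$, and $u_1$ is the part of $u$ composed of the primes dividing $n_1$. The coefficient $E(n_1,l_1,u_1)$ is the product of the corresponding $E_p$ over $p\mid n_1$, and
\begin{align*}
S_1&=\sum_{n\in\II}\mu(n)\lambda(n)\xi(n)\psi_1(n)\ov\chi_n(un_1^6)(\Nm n)^{it_1}V_0(\Nm(nn_1)/N),\\
S_2&=\sum_{l\in\II}\mu^2(l)\psi_2(l)\chi_l(un_1^6)(\Nm l)^{it_2}V_0(\Nm(ll_1)/L).
\end{align*}
We fix $n_1,l_1,u_1$, write $u=u_1u'$, and sum over $u'$ in dyadic ranges.

If $u$ is not principal, Lemma~\ref{lind}(1) gives $S_2\ll Q^\eps(L/\Nm l_1)^t$ for $t=1/2$, and hence also for $t=3/4$. We bound the sum of $|S_1|$ over $u'$ by Lemma~\ref{mobius} with $m=u_1n_1^6$. Then \eqref{expanded} is bounded by a sum of three expressions
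\begin{equation}\label{three}
Q^\eps\frac H{(NL)^{1/2}}\sum_{n_1,l_1,u_1}|E(n_1,l_1,u_1)|\Big(\frac N{\Nm n_1}\Big)^\sigma\Big(\frac L{\Nm l_1}\Big)^t\Big(\frac U{\Nm u_1}\Big)^z,
\end{equation}
with $(\sigma,t,z)$ running over the first three points of Lemma~\ref{Ebound}. Only primes with $P\ll N$ occur, and $\prod_{P\ll N}(1+O(1/P))\ll Q^\eps$. So \eqref{three} is
\[ \ll Q^\eps H^{1-z}N^{\sigma+z-1/2}L^{t+z-1/2}. \]
These are the last three terms of $\mathcal{E}$.

If $u$ is principal, then $S_2\ll L/\Nm l_1$ trivially, and $S_1\ll Q^\eps(N/\Nm n_1)^\beta$ by Lemma~\ref{lind}(3). The number of $u'$ of norm at most $U'$ in a coset of $K^{\times6}$ is $O(U'^{1/6})$. We thus obtain \eqref{three} with $(\sigma,t,z)=(\beta,1,1/6)$. This case is covered by the fourth point of Lemma~\ref{Ebound}, and the bound for $\Sigma^\sharp$ follows.
\end{proof}

\section{Proof of Theorem~\ref{main}}

Suppose that $\beta>67/68$, and put $\eta=\frac12(\beta-\frac{67}{68})$, so that $0<\eta\le1/136$. Some twist of $\pi$ has a zero $\rho$ with $\Re\rho>\beta-\eta/3$. Twisting changes neither $\beta$ nor Hypothesis L, so we may assume that $L(\rho,\pi\otimes\xi)=0$. We fix $q$ after this choice. By \cite{JS} we have $\Re\rho<1$. Hence Theorem~\ref{sumformula} applies with $s_0=\rho-1/3$, and we take $\psi$ and $V$ from it. \newline

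Let $w\ge0$ be a non-zero smooth function supported in $[1/2,2]$. For large $Y$ put
\[ H=Y^{1/2-\eta},\qquad L=Y^{7/34},\qquad Z=H^{5/6}L^{2/3}Y^{-1/3}=Y^{15/68-5\eta/6}. \]
Each term of $\mathcal{E}(H,Y,L)$ is at most $Y^{41/34}$. Therefore
\begin{equation}\label{Esize}
\mathcal{E}(H,Y,L)\ll ZY^{67/68+5\eta/6}\le ZY^{\beta-\eta}.
\end{equation}
With $C=C_\psi$, we evaluate
\[ \mathcal{S}=\sum_{(h,q)=1}\ \sum_{n,l}\ov{c_1(n,h)c_2(n,l)}\ \mathcal{C}(n,l,h)\,V\Big(\frac{\Nm n}Y\Big)w\Big(\frac{\Nm l}L\Big)w\Big(\frac{\Nm h}H\Big) \]
in two ways. Both use a smooth dyadic partition of the sum over $n$. By \eqref{adm}, an admissible weight at scale $Y_0\ge1$ has size
\[ \ll\min\big((N/Y_0)^{-1/2-\eps},(N/Y_0)^{-2}\big) \]
on the piece $\Nm n\asymp N$, and so do its logarithmic derivatives. All exponents of $N$ in Lemma~\ref{split} lie in $[1/2,1]$. The sum over the pieces therefore satisfies the bounds of that lemma with $N=Y_0$. \newline

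First we apply Theorem~\ref{sumformula} to the sum over $n$, for each class of $l$ and $h$. This expresses $\mathcal{S}$ as $Y/H^2$ times sums of the form \eqref{Sigma}, with admissible weights at the scale $Y'=H^4/Y=Y^{1-4\eta}$. Note that $Y/H^2=(Y/Y')^{1/2}$. A power $N^s$ in Lemma~\ref{split} therefore yields $Y^{s-4\eta(s-1/2)}$. Using \eqref{Esize} and $\beta-5/6>1/8$, we get
\begin{equation}\label{upper}
\mathcal{S}\ll Y^\eps\big(\mathcal{E}(H,Y,L)+ZY^{\beta-4\eta(\beta-5/6)}\big)\ll ZY^{\beta-\eta/2+\eps}.
\end{equation}

Next we apply Lemmas~\ref{transform} and \ref{split} directly. Now $c^*(n,l,u)$ is the Ramanujan sum of $u$ modulo $\qq$, divided by $\Nm\qq$. So $\psi_1=\psi_2=1$, and the principal $u$ are the non-zero sixth powers. If $\mathcal{S}^\sharp$ is their contribution, then
\begin{equation}\label{direct}
\mathcal{S}=\mathcal{S}^\sharp+O(ZY^{\beta-\eta+\eps}).
\end{equation}
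As $\qq$ is a sixth power, the Ramanujan sum of a sixth power $u$ vanishes unless $u=\qq v^6$. It then has a constant positive value. Define $w_1$ by $w_1(\Nm y)=\int w(\Nm z)e(-zy)\,\dif z$. Its Mellin transform is holomorphic for $\Re z>0$. By Mellin inversion, $\mathcal{S}^\sharp$ is a non-zero constant times
\begin{multline}\label{triple}
\int_{(2)}\int_{(2)}\int_{(2)}\tilde V(\sigma+z-\tfrac12)\,\tilde w(t+z-\tfrac12)\,\tilde w_1(z)\,\mathcal{D}(\sigma,t,z)\\
\times H^{1-z}Y^{\sigma+z-1/2}L^{t+z-1/2}\,\dif\sigma\,\dif t\,\dif z,
\end{multline}
where, with $(v)$ running over the non-zero ideals,
\[ \mathcal{D}(\sigma,t,z)=\sum_{(v)}\sum_{n,l}\frac{D(n,l,v^6)}{(\Nm n)^\sigma(\Nm l)^t(\Nm v)^{6z}}. \]

This series is an Euler product. By \eqref{local} and Lemma~\ref{Ebound}, its factor at $p$ is
\[ 1-\lambda(p)\xi(p)P^{-\sigma}+P^{-t}+P^{-6z}+O(P^{-13/12}) \]
in the region $\Re\sigma\ge49/50$, $\Re t\ge9/10$, $\Re z\ge4/25$. Consequently
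\[ \mathcal{D}(\sigma,t,z)=\frac{\zeta_K(6z)\,\zeta_K^q(t)}{L^q(\sigma,\pi\otimes\xi)}\,\mathcal{H}(\sigma,t,z),\qquad\mathcal{H}=\prod_p\big(1+O(P^{-13/12})\big). \]
The function $\mathcal{H}$ is holomorphic and bounded in this region. It has no zeros there, because all small primes divide $q$.

In \eqref{triple} we move the contours to $\Re\sigma=\beta+\eps$, $\Re t=1+\eps$ and $\Re z=1/6+\eps$, using Lemma~\ref{lind}(3). We then move $t$ to $\Re t=9/10$ and, in the residue at $t=1$, move $z$ to $\Re z=4/25$. The two remaining integrals are
\[ \ll ZY^{\beta+\eps}\big(L^{-1/10}+(YL/H)^{-1/150}\big)\ll ZY^{\beta-\eta/2+\eps}. \]
The residue at $t=1$, $z=1/6$ is a non-zero constant times $\tilde w(2/3)\,\tilde w_1(1/6)\,Z\,\mathcal{G}(Y)$, where
\[ \mathcal{G}(Y)=\frac1{2\pi i}\int_{(2)}G(\sigma)Y^\sigma\,\dif\sigma,\qquad G(\sigma)=\frac{\tilde V(\sigma-1/3)\,\mathcal{H}(\sigma,1,1/6)}{L^q(\sigma,\pi\otimes\xi)}. \]
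Clearly $\tilde w(2/3)>0$. Also $\tilde w_1(1/6)>0$, since the Fourier transform of $(\Nm y)^{-5/6}$ is a positive multiple of $(\Nm z)^{-1/6}$. Comparing with \eqref{upper} and \eqref{direct}, we conclude that
\[ \mathcal{G}(Y)\ll Y^{\beta-\eta/2+\eps}\qquad(Y\to\infty). \]

Trivially $\mathcal{G}(Y)\ll Y^2$ for all $Y>0$. So $\int_0^\infty\mathcal{G}(Y)Y^{-\sigma-1}\dif Y$ is holomorphic for $\beta-\eta/3<\Re\sigma<2$. It equals $G(\sigma)$ for $1<\Re\sigma<2$, and hence $G$ is holomorphic at $\rho$. But at $\rho$ the denominator of $G$ vanishes and the numerator does not. This contradiction proves Theorem~\ref{main}. \qed

\section{Notes}

The hypothesis on $L$-functions of degree two enters only through Lemma~\ref{lind}(2), in the proof of Lemma~\ref{mobius}. There it disposes of the factors $\mathcal{L}$ and leaves a power of a short polynomial. Without it, one must also estimate products of a few long sums of $\lambda(n)\ov\chi_n(u)$. The hardest case seems to be that of three sums of length $U^{2/3}$, each of size $U^{1/2}$ on a set of $U^{2/3}$ values of $u$. Such a set is consistent even with a perfectly orthogonal large sieve inequality. Moreover, Gauss sums prevent characters of higher order from being perfectly orthogonal; see \cite{DR,dFDH} and the large sieve of A. de Faveri \cite{dF}. We were unable to exclude this configuration. \newline

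We have not tried to optimize the number $67/68$. Any exponent below $2/3$ in place of $31/48$ in Lemma~\ref{mobius} leads to some zero-free half-plane, and a smaller exponent leads to a wider one. The curves with $j=0$ are omitted because their base change to $K$ is not cuspidal. Their $L$-functions are Hecke $L$-functions of $K$.

\begin{thebibliography}{99}

\bibitem{BZ} S. Baier and L. Zhao, \emph{On the low-lying zeros of Hasse-Weil $L$-functions for elliptic curves}, Adv. Math. 219 (2008), 952--985.

\bibitem{BGL} V. Blomer, L. Goldmakher and B. Louvel, \emph{$L$-functions with $n$-th-order twists}, Int. Math. Res. Not. (2014), 1925--1955.

\bibitem{Br} A. Brumer, \emph{The average rank of elliptic curves I}, Invent. Math. 109 (1992), 445--472.

\bibitem{dF} A. de Faveri, \emph{Optimal large sieve for fixed order characters}, arXiv:2610.04045.

\bibitem{dFDH} A. de Faveri, A. Dunn and J. Hoffstein, \emph{Non-orthogonality of the cubic and quartic large sieves via Rankin-Selberg}, arXiv:2607.07911.

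\bibitem{DR} A. Dunn and M. Radziwi\l\l, \emph{Bias in cubic Gauss sums: Patterson's conjecture}, Ann. of Math. 200 (2024), 967--1057.

\bibitem{HT} G. Hal\'asz and P. Tur\'an, \emph{On the distribution of roots of Riemann zeta and allied functions I}, J. Number Theory 1 (1969), 121--137.

\bibitem{HB1} D. R. Heath-Brown, \emph{Prime numbers in short intervals and a generalized Vaughan identity}, Canad. J. Math. 34 (1982), 1365--1377.

\bibitem{HB2} D. R. Heath-Brown, \emph{Kummer's conjecture for cubic Gauss sums}, Israel J. Math. 120 (2000), 97--124.

\bibitem{HB3} D. R. Heath-Brown, \emph{The average analytic rank of elliptic curves}, Duke Math. J. 122 (2004), 591--623.

\bibitem{He} E. Hecke, \emph{Lectures on the Theory of Algebraic Numbers}, Graduate Texts in Math. 77, Springer, 1981.

\bibitem{IK} H. Iwaniec and E. Kowalski, \emph{Analytic Number Theory}, Amer. Math. Soc. Colloq. Publ. 53, 2004.

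\bibitem{JL} H. Jacquet and R. P. Langlands, \emph{Automorphic Forms on $\mathrm{GL}(2)$}, Lecture Notes in Math. 114, Springer, 1970.

\bibitem{JS} H. Jacquet and J. A. Shalika, \emph{A non-vanishing theorem for zeta functions of $\mathrm{GL}_n$}, Invent. Math. 38 (1976), 1--16.

\bibitem{KP} D. A. Kazhdan and S. J. Patterson, \emph{Metaplectic forms}, Publ. Math. Inst. Hautes \'Etudes Sci. 59 (1984), 35--142.

\bibitem{Ku} T. Kubota, \emph{On Automorphic Functions and the Reciprocity Law in a Number Field}, Kinokuniya, Tokyo, 1969.

\bibitem{La} R. P. Langlands, \emph{Base Change for $\mathrm{GL}(2)$}, Ann. of Math. Stud. 96, Princeton Univ. Press, 1980.

\bibitem{Liu} B. Liu, \emph{Zero-free half-planes for Hecke $L$-functions over number fields and Quasi-Riemann Hypothesis}, arXiv:2610.26835.

\bibitem{MW} C. M\oe glin and J.-L. Waldspurger, \emph{Spectral Decomposition and Eisenstein Series}, Cambridge Tracts in Math. 113, Cambridge Univ. Press, 1995.

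\bibitem{OAI} OpenAI, \emph{The Quasi-Riemann Hypothesis: A Zero-Free Half-Plane $\Re s>7/8$}, preprint, September 2026, \texttt{github.com/openai/math}.

\bibitem{Pa} S. J. Patterson, \emph{A cubic analogue of the theta series I, II}, J. Reine Angew. Math. 296 (1977), 125--161 and 217--220.

\bibitem{Pi} J. Pintz, \emph{A consequence of the classical Lindel\"of Hypothesis for the density of zeros of general Dirichlet series}, arXiv:2611.34587.

\bibitem{Ti} E. C. Titchmarsh, \emph{The Theory of the Riemann Zeta-Function}, second edition, Oxford Univ. Press, 1986.

\bibitem{Yo} M. P. Young, \emph{Low-lying zeros of families of elliptic curves}, J. Amer. Math. Soc. 19 (2006), 205--250.

\end{thebibliography}

\end{document}
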